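\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,times,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}

\title{A $(1+\varepsilon)$-approximation algorithm for total flow time\\ on parallel machines in quasipolynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study total flow time on identical parallel machines. Jobs arrive over time and may be interrupted and resumed on any machine, and the goal is to minimize the total time that they spend in the system. The best known approximation ratio for $n$ jobs and $m$ machines is $O(\log\min\{n/m,P\})$, where $P$ is the ratio of the largest to the smallest processing time [Leonardi and Raz, STOC 1997]. Without migration, constant ratios are ruled out by hardness results. With migration, it has been open whether a similar barrier exists.

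We give a deterministic $(1+\eps)$-approximation algorithm that runs in quasi-polynomial time, for any number of machines and arbitrary processing times. Hence the problem is not $\mathsf{APX}$-hard, unless $\mathsf{NP}$ has quasi-polynomial time algorithms. Once $m$ exceeds a polylogarithmic threshold, the running time is polynomial. Both results extend to weighted flow time with polylogarithmically bounded weights. We build on the way in which Armbruster, Rohwedder, and Wiese create slack on a single machine. We let a small fraction of the jobs of each size finish late, use the freed capacity to round a linear program, and show that the late jobs never pile up.
\end{abstract}

\section{Introduction}

One of the basic problems in scheduling is to serve a stream of jobs on several machines with small average delay. There are $m$ identical machines and a set $J$ of $n$ jobs, and job $j$ has a processing time $p_j\in\mathbb{N}$ and a release time $r_j\in\mathbb{N}_0$. At any moment, a machine works on at most one job and a job runs on at most one machine. A job may be preempted and continued later, possibly on another machine. If job $j$ completes at time $C_j$, its \emph{flow time} is $C_j-r_j$. We want to minimize the total flow time $\sum_j (C_j-r_j)$. In three-field notation this is $P\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$.

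On one machine it is optimal to always run the job with the shortest remaining processing time (SRPT)~\cite{Schrage}. The problem is $\mathsf{NP}$-hard on two machines~\cite{DLY} and strongly $\mathsf{NP}$-hard in general~\cite{Baptiste}. Leonardi and Raz~\cite{LR} proved that SRPT is an $O(\log\min\{n/m,P\})$-approximation, where $P=\max_j p_j/\min_j p_j$, and that no online algorithm is asymptotically better. To our knowledge, this is still the best offline guarantee when $m$ is part of the input, even in quasi-polynomial time. Schuurman and Woeginger~\cite{SW} included the approximability of the problem, and in particular the existence of a constant factor approximation, in their list of ten open problems in scheduling.

More is known if migration is forbidden. A logarithmic ratio is still achievable~\cite{AALR}, and there are superconstant hardness results~\cite{GK,GKM}. For a constant number of machines, Bansal~\cite{Bansal} gave a quasi-polynomial time approximation scheme. Its dynamic program stores information for each machine, so the running time is exponential in $m$.

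The difficulty is that lost machine time may never be recovered. Suppose that a schedule leaves a few machines idle while the optimum keeps them busy, and that afterwards short jobs occupy all machines for a long period. Then the unfinished work stays in the system throughout this period. This can happen once for every scale of processing times, and each time it can leave $\Omega(m)$ jobs behind. For the same reason we cannot round processing times to powers of $1+\eps$, and we cannot overload the machines even slightly.

\subsection{Our contribution}

We show that with migration the logarithmic loss can be avoided altogether. All our algorithms are deterministic. In quasi-polynomial running times we omit a factor that is polynomial in the input length.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, total flow time on identical machines with preemption and migration can be approximated within a factor of $1+\eps$ in time $2^{\poly(\log n,\,1/\eps)}$.
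\end{theorem}

In particular, the problem is not $\mathsf{APX}$-hard, and the hardness results for schedules without migration do not carry over to it, unless $\mathsf{NP}\subseteq\mathrm{DTIME}(2^{\poly(\log n)})$. With many machines, where dynamic programming fails, we even obtain polynomial running time.

\begin{theorem}\label{thm:many}
There is a constant $c$ such that for every $\eps\in(0,1)$ and every instance with $m\ge c\,\eps^{-5}\log^7(n/\eps)$, a $(1+\eps)$-approximation can be computed in time polynomial in the input length and $1/\eps$.
\end{theorem}

Our proofs also allow weights from a bounded range.

\begin{theorem}\label{thm:weights}
Suppose that each job has a weight $w_j\in[1,W]$. Then $\sum_j w_j(C_j-r_j)$ can be approximated within a factor of $1+\eps$ in time $2^{\poly(W,\,\log n,\,1/\eps)}$. If $m\ge c\,W^4\eps^{-5}\log^7(nW/\eps)$, the running time is polynomial in the input length, $W$, and $1/\eps$.
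\end{theorem}

Below these thresholds on $m$ our running time is not polynomial. In that range we answer the question for a constant factor approximation only in quasi-polynomial time.

Our starting point is the algorithm of Armbruster, Rohwedder, and Wiese~\cite{ARW} for the general scheduling problem on one machine. They sort the possible delays of jobs into groups of similar size and cost. If the optimum uses only polylogarithmically many members of a group, they guess these members. Otherwise, they delay roughly an $\eps/\log T$ fraction of additional jobs, where $T$ is the time horizon. The resulting slack pays for replacing an exact profile by a coarse one. A related step appears in the work of H\"ohn, Mestre, and Wiese~\cite{HMW}. The geometric covering problem in~\cite{ARW} has one constraint for each time interval, and such constraints do not capture feasibility on parallel machines. We therefore apply the idea directly to schedules.

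If $m$ is large, we solve a linear program in which each job chooses a distribution over ways of being processed. We set aside roughly an $\eps/\log T$ fraction of the jobs of each size class, which we call \emph{buffer jobs}. Every other job follows one choice from its distribution. At times when a class uses many machines, the capacity freed by its buffer jobs exceeds the rounding error. At times when it uses few machines, this is false. There we replace the individual schedules by coarse ones: we form blocks of jobs with consecutive release times, and the jobs of a block share the capacity that the linear program gave to the next block.

The buffer jobs must then live on whatever capacity their class has left. This capacity equals their total size, with nothing to spare, and some of it comes at times when they cannot use it. The main point of our analysis is that the wasted capacity does not accumulate, no matter how long the instance is. As a result, the number of waiting buffer jobs is always at most $\eps m$ plus a small fraction of the number of jobs that are alive in the linear program. A job needs to wait only while all $m$ machines are busy, and so the term $\eps m$ costs only $\eps\sum_j p_j$.

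If $m$ is polylogarithmic, we guess instead. Whenever few jobs of a class are alive, we remember all of them. Whenever many are alive, an exchange argument lets us process them almost in the order of their release, on exactly the same capacity.

\subsection{Other related work}

For the sum of completion times, which has the same optimal schedules as total flow time, there is a PTAS on identical machines~\cite{Afrati}. SRPT matches the optimal flow time if its machines are faster by a factor of $2-1/m$~\cite{PSTW}. On unrelated machines, total flow time has a polylogarithmic approximation~\cite{BK}. Weighted flow time on one machine admits a PTAS~\cite{ARW23}. For arbitrary cost functions on identical machines with migration, a constant ratio is known when all jobs are released together~\cite{BB}.

We use several known tools. Our linear program is a configuration LP of the kind studied by Sviridenko and Wiese~\cite{SvW}. The shift between blocks is a form of linear grouping~\cite{VL}, and the deterministic rounding is Raghavan's method~\cite{Raghavan}. Bounding a backlog by going back to the last idle time is the argument of Leonardi and Raz~\cite{LR}. Our dynamic program for few machines follows Chekuri and Khanna~\cite{CK} and Bansal~\cite{Bansal}. We prove it in full because we need it with migration and with an explicit dependence on $m$.

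\section{Algorithmic framework}\label{sec:framework}

We treat the weighted objective throughout; total flow time is the case $W=1$. We assume that $n\ge2$ and that $W$ and $1/\eps\ge4$ are integers. The jobs are numbered such that $r_1\le\dots\le r_n$, and we write $p(J):=\sum_j p_j$. Let $T$ be the smallest power of two with $T\ge Wn^4/\eps$, and let $L:=1+\log_2T$. An instance with integral processing and release times is \emph{bounded} if $r_n+p(J)\le T$.

For an integer $t\ge1$, \emph{slot} $t$ is the time interval $(t-1,t]$. A \emph{plan} assigns a rate $x_{j,t}\in[0,1]$ to each job $j$ and each slot $t>r_j$ such that
\[
\sum_t x_{j,t}=p_j\quad\text{for each job } j,\qquad \sum_j x_{j,t}\le m\quad\text{for each slot } t.
\]
The completion time $C_j$ is the last slot with $x_{j,t}>0$, and $j$ is \emph{alive} in slot $t$ if $r_j<t\le C_j$. Thus the cost of a plan is the sum, over all slots, of the weight of the alive jobs. A plan with rates in $\{0,1\}$ is a \emph{slotted schedule}. It is \emph{eager} if in each slot all alive jobs run or $m$ jobs run. An eager schedule of a bounded instance ends by time $T$.

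We prove the next two lemmas in Section~\ref{sec:reduction}.

\begin{lemma}\label{lem:plans}
Any plan can be turned into an eager slotted schedule without increasing any completion time. This takes time polynomial in $n$ and the largest completion time.
\end{lemma}

\begin{lemma}\label{lem:reduction}
Any instance can be transformed into a bounded instance with the same $n$, $m$, and weights, such that an $\alpha$-approximation of the best slotted schedule for the latter yields an $\alpha(1+4\eps)$-approximation for the former. Both steps take time polynomial in the input length and $T$.
\end{lemma}

For a bounded instance, let $\OPT$ be the cost of the best slotted schedule. We give two algorithms, in Sections~\ref{sec:many} and~\ref{sec:few} respectively.

\begin{lemma}\label{lem:many}
There is a threshold $m_0=O(W^4L^7/\eps^5)$ such that, for bounded instances with $m\ge m_0$, we can compute a slotted schedule of cost at most $(1+2\eps)^2\,\OPT$ in time polynomial in the input length and $T$.
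\end{lemma}

\begin{lemma}\label{lem:few}
For bounded instances, we can compute a slotted schedule of cost at most $(1+13\eps)\OPT$ in time $2^{O(mL^3/\eps^3)}$.
\end{lemma}

We apply Lemma~\ref{lem:reduction}, followed by Lemma~\ref{lem:many} if $m\ge m_0$ and by Lemma~\ref{lem:few} otherwise. Since $L=O(\log(nW/\eps))$, dividing $\eps$ by a constant gives Theorem~\ref{thm:weights}. Theorems~\ref{thm:main} and~\ref{thm:many} are its special case $W=1$.

\section{Reduction}\label{sec:reduction}

Both proofs in this section are standard. The first one uses the flow formulation of Horn~\cite{Horn}.

\begin{proof}[Proof of Lemma~\ref{lem:plans}]
Consider the network in which job $j$ supplies $p_j$ units, each slot absorbs at most $m$ units, and $j$ has an arc of capacity $1$ to each slot in which it is alive. The plan is a feasible flow. Hence we can compute an integral flow, which is a slotted schedule. While some slot has a free machine and an alive job that does not run, we move the last unit of this job to that slot. No completion time increases. Each move decreases $\sum_{j,t}t\,x_{j,t}$, so we reach an eager schedule after polynomially many moves.
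\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $F^*\ge p_{\max}:=\max_jp_j$ be the optimal cost of the given instance, and let $\gamma:=\eps p_{\max}/(Wn^2)$. Round all release times and processing times up to multiples of $\gamma$, and use slots of length $\gamma$.

Take an optimal schedule and delay it by $\gamma$. At the completion of each job $j$, insert a period of length $\gamma$ in which only the additional work of $j$ is done. This is a schedule for the rounded instance, and each completion time has grown by at most $(n+1)\gamma$. Recording the work done in each slot gives a plan and adds at most another $\gamma$. By Lemma~\ref{lem:plans}, the rounded instance has a slotted schedule of cost at most $F^*+Wn(n+2)\gamma\le(1+3\eps)F^*$. Conversely, any schedule for the rounded instance yields one for the given instance whose cost is larger by at most $Wn\gamma\le\eps F^*$.

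Now scale time such that $\gamma=1$ and shift it such that $r_1=0$. Then $p(J)\le Wn^3/\eps$. If $r_{j+1}-r_j\ge p(J)$, every eager schedule finishes the jobs $1,\dots,j$ by time $r_j+p(J)$. Hence we can shorten each such gap to $p(J)$, and the eager schedules before and after this change correspond to each other at equal cost. By Lemma~\ref{lem:plans} it suffices to consider eager schedules. Afterwards $r_n+p(J)\le n\cdot p(J)\le T$.
\end{proof}

\section{Algorithm for many machines}\label{sec:many}

In this section we prove Lemma~\ref{lem:many}. We use the parameters
\[
\delta:=\frac{\eps}{32WL},\qquad
\Delta:=\frac{\lceil\ln(30LT/\delta)\rceil}{\delta},\qquad
H:=\frac{\Delta}{\delta},\qquad
M:=2H,\qquad
G:=\frac{2L^2}{\eps\delta}.
\]
Here $\delta$ governs the fraction of buffer jobs and $\Delta=O(L/\delta)$ is an additive rounding error. We set
\[
m_0:=(2MG+\Delta)/\delta=O\big(L^3/(\eps\delta^4)\big)=O(W^4L^7/\eps^5)
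\]
and $\beta:=\delta m$. The assumption $m\ge m_0$ says that
\begin{equation}\label{eq:beta}
\beta\ \ge\ 2MG+\Delta\ \ge\ H\ \ge\ 1.
\end{equation}

\subsection{Definition of a structured fractional solution}

We first restrict the completion times to a sparse set. For $d\in\{1,\dots,T\}$ let $g(d)$ be the largest power of two that divides $d$. We call $d$ a \emph{deadline for $j$} if $0<d-r_j\le 2g(d)/\eps$.

\begin{lemma}\label{lem:deadlines}
\begin{enumerate}
\item[(a)] For each job $j$ and each integer $C\in(r_j,T]$ there is a deadline $d\ge C$ for $j$ with $d-r_j\le(1+2\eps)(C-r_j)$.
\item[(b)] For each slot $t$, at most $2L/\eps$ values $d\ge t$ are a deadline for some job $j$ with $r_j<t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $F:=C-r_j$, let $g\ge1$ be the smallest power of two with $g\ge\eps F$, and round $C$ up to a multiple $d$ of $g$. Then $d\le T$, since $g$ divides $T$. Moreover $d-C\le g-1\le2\eps F$, and so $d-r_j\le2F\le2g(d)/\eps$.

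(b) Such a value satisfies $t\le d<t+2g(d)/\eps$. There are $L$ possibilities for $g(d)$, and each leaves at most $2/\eps$ possibilities for $d$.
\end{proof}

We solve the following linear program, in which $d$ ranges over the deadlines for $j$ and $t$ over the slots in $(r_j,d]$.
\begin{align*}
\min\ \sum_{j,d}w_j(d-r_j)\,y_{j,d}&\\
\textstyle\sum_d y_{j,d}&=1&&\text{for all } j\\
\textstyle\sum_t x_{j,d,t}&=p_j\,y_{j,d}&&\text{for all } j,d\\
\textstyle\sum_{j,d} x_{j,d,t}&\le m&&\text{for all } t\\
0\le x_{j,d,t}&\le y_{j,d}&&\text{for all } j,d,t.
\end{align*}
Let $\LP$ be its optimal value. Applying Lemma~\ref{lem:deadlines}(a) to an optimal eager schedule gives
\begin{equation}\label{eq:lp}
\LP\le(1+2\eps)\OPT.
\end{equation}

\paragraph{Options.}
If $y_{j,d}>0$, the vector $(x_{j,d,t}/y_{j,d})_t$ has entries in $[0,1]$ that sum to the integer $p_j$. In polynomial time we write it as a convex combination of $0/1$-vectors with exactly $p_j$ ones. In this way we obtain polynomially many \emph{options}. An option $o$ consists of a job $j$, a deadline $d_o$ for $j$, and a set $S_o$ of $p_j$ slots in $(r_j,d_o]$. We write $r_o:=r_j$ and $p_o:=p_j$. It has a \emph{mass} $y_o>0$, and the options of each job have total mass $1$.

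An option is \emph{open} in slot $t$ if $r_o<t\le d_o$. Let $N(t)$ be the total mass of these options. Since $w_j\ge1$ and $d_o-r_o\ge p_o$, we have
\begin{equation}\label{eq:N}
p(J)\ \le\ \sum_tN(t)\ \le\ \LP.
\end{equation}

\paragraph{Classes.}
\emph{Class} $k$ consists of the jobs with $2^k\le p_j<2^{k+1}$ and of their options. There are at most $L$ classes. Let $N_k(t)$ be the mass of the options of class $k$ that are open in slot $t$, and let $h_k(t)$ be the mass of those with $t\in S_o$. Then $\sum_kh_k(t)\le m$. Up to time $T$, we will process class $k$ at a total rate of at most $h_k(t)$, so different classes do not interfere.

Slot $t$ is \emph{thick} for class $k$ if $h_k(t)\ge H$, and \emph{thin} otherwise. For an option $o$, let $u_o$ be the number of slots in $S_o$ that are thin for its class.

\paragraph{Groups, blocks, and pools.}
Within each class, we partition the options with $u_o\ge1$ into \emph{groups} according to the pair $(d_o,\lfloor\log_{1+\delta}u_o\rfloor)$. We sort each group by release time and cut it into consecutive \emph{blocks} $B_1,\dots,B_z$. Each block has mass exactly $M$, except that $B_z$ may have less. To achieve this we split an option into two copies where necessary. We \emph{discard} the last two blocks of each group, or its only block if $z=1$. Discarded options still count in $y$, $N_k$, and $h_k$, but no job will choose them.

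The \emph{pool} of block $B_i$ is the capacity that it uses in thin slots:
\[
\pi_i(t):=\sum_{o\in B_i:\ t\in S_o}y_o\quad\text{for thin } t,
\qquad U_i:=\sum_{t\text{ thin}}\pi_i(t)=\sum_{o\in B_i}y_ou_o.
\]
In each thin slot $t$, the pools of class $k$ sum to $h_k(t)$.

\begin{lemma}\label{lem:groups}
For each class and slot $t$, at most $G$ groups of the class contain an option that is open in $t$. The discarded options of the class that are open in $t$ have mass at most $2MG$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:deadlines}(b) there are at most $2L/\eps$ possible deadlines. Since $1\le u_o\le T$ and $\log_2(1+\delta)\ge\delta$, there are at most $L/\delta$ values of $\lfloor\log_{1+\delta}u_o\rfloor$. Each group has discarded mass at most $2M$.
\end{proof}

\subsection{Algorithm}

\paragraph{Choosing the options.}
Consider the following random experiment. Independently, each job chooses at most one of its options, where a non-discarded option $o$ is chosen with probability $(1-4\delta)y_o$. A job that chooses an option is \emph{regular}, and all other jobs are \emph{buffer jobs}. Let $X$ be the set of chosen options, let $d_j$ be the chosen deadline of a regular job $j$, and define
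\[
c(X):=\sum_{j\text{ regular}}w_j(d_j-r_j)+\sum_{j\text{ buffer}}w_jp_j .
\]
Every option satisfies $d_o-r_o\ge p_o$, and hence $\E[c(X)]\le\LP$.

For a vector $a$ indexed by the options, write $a(y):=\sum_oa_oy_o$ and $a(X):=\sum_{o\in X}a_o$. We want these two values to be close for the following \emph{test vectors}. For each class $k$ and each slot $t\le T$ there are four of them. They are zero except on the options of class $k$ that are open in $t$, where they are given by
\begin{itemize}
\item[(T1)] $a_o=1$ if $t\in S_o$, and $a_o=0$ otherwise,
\item[(T2)] $a_o=p_o/2^{k+1}$,
\item[(T3)] $a_o=|\{t'\in S_o: t'\ge t,\ t'\text{ thick}\}|/2^{k+1}$,
\item[(T4)] $a_o=|\{t'\in S_o: t'<t,\ t'\text{ thick}\}|/2^{k+1}$.
\end{itemize}
In addition, the indicator vector of each non-discarded block is a test vector. There are at most $n$ such blocks, since each has mass $M\ge1$. So we have at most $5LT$ test vectors, and all their entries lie in $[0,1]$. We prove the next lemma in Section~\ref{sec:rounding}.

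\begin{lemma}\label{lem:rounding}
In deterministic polynomial time we can compute an outcome $X$ of the experiment such that $c(X)\le(1+2\delta)\LP$ and every test vector $a$ satisfies
\begin{equation}\label{eq:test}
(1-5\delta)\,a(y)-\beta\ \le\ a(X)\ \le\ (1-3\delta)\,a(y)+\Delta .
\end{equation}
\end{lemma}

We fix this outcome and build a plan from it, one class at a time.

\paragraph{Regular jobs.}
A regular job with option $o$ runs at rate $1$ in each thick slot of $S_o$. If $u_o\ge1$, then $o$ lies in a non-discarded block $B_i$ of some group. In this case the job does its remaining $u_o$ units of work in the pool of the \emph{next} block: in each thin slot $t$ it runs at rate
\[
u_o\cdot\pi_{i+1}(t)/U_{i+1}.
\]
The \emph{leftover} $\ell_k(t)$ is $h_k(t)$ minus the total rate of the regular jobs of class $k$ in slot $t$. We show below that it is non-negative.

\paragraph{Buffer jobs.}
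In each slot $t\le T$ we go through the unfinished buffer jobs of class $k$ with $r_j<t$ in the order of their indices. Each of them receives the minimum of $1$, its remaining work, and the part of $\ell_k(t)$ that is still unused. After slot $T$, every unfinished buffer job runs on a machine of its own until it completes.

Finally, we apply Lemma~\ref{lem:plans} to this plan and output the resulting eager schedule.

\subsection{Analysis}

We first check that the regular jobs fit and that they leave only little capacity in each slot.

\begin{lemma}\label{lem:regular}
Each regular job $j$ receives exactly $p_j$ units of work, at rates of at most $1$ and within $(r_j,d_j]$. For each class $k$ and slot $t\le T$ we have $0\le\ell_k(t)\le6\beta$. Moreover, in a thin slot $t$, the jobs that chose an option from a block $B_i$ have a total rate of at most $\pi_{i+1}(t)$.
\end{lemma}
\begin{proof}
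Let $o$ be the option of $j$. The job receives $p_j-u_o$ units in thick slots and $u_o$ units in thin slots. Suppose that $o\in B_i$. The options in $B_{i+1}$ have the same deadline as $o$ and are released no earlier, so $\pi_{i+1}$ vanishes outside $(r_j,d_j]$. Since $B_i$ is not discarded, $B_{i+1}$ has mass $M$, and thus $U_{i+1}\ge Mu_o/(1+\delta)$. Therefore the rate of $j$ in a thin slot $t$ is at most
\[
(1+\delta)\,\pi_{i+1}(t)/M\ \le\ 2H/M\ =\ 1 .
\]
By \eqref{eq:test}, the number of chosen options in $B_i$ is at most $(1-3\delta)M+\Delta\le(1-\delta)M$. Hence their total rate is at most $\pi_{i+1}(t)$.

Each pool serves only one block. So in a thin slot we get $0\le\ell_k(t)\le h_k(t)<H\le\beta$. In a thick slot, the total rate of the regular jobs is $a(X)$ for the vector (T1), and $a(y)=h_k(t)$. As $\Delta=\delta H\le\delta h_k(t)$, inequality \eqref{eq:test} gives $0\le\ell_k(t)\le5\delta h_k(t)+\beta\le6\beta$.
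\end{proof}

Next we compare the work of the buffer jobs with the capacity left for them. For $1\le t\le T+1$ define the \emph{balance}
\[
\Phi_k(t):=\sum_{\substack{j\text{ buffer job of class }k\\ r_j<t}}p_j\ -\ \sum_{t'<t}\ell_k(t').
\]
It would be the backlog of these jobs at the start of slot $t$ if they could use all of the leftover. Although it is a sum over the whole past, it is controlled by the options that are open in slot $t$. We prove this in Section~\ref{sec:balance}.

\begin{lemma}\label{lem:balance}
Let $p:=2^k$. For $1\le t\le T+1$ we have $-2p\beta\le\Phi_k(t)\le p\,(10\delta N_k(t)+4\beta)$.
\end{lemma}

The lower bound limits how much capacity can ever be wasted. Together with the upper bound, it limits the number of alive buffer jobs.

\begin{lemma}\label{lem:buffer}
The algorithm constructs a plan that ends by time $2T$. In each slot $t$, at most $10\delta N(t)+\eps m/W$ buffer jobs are alive in this plan.
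\end{lemma}
\begin{proof}
Fix a class $k$, let $p:=2^k$, and let $t\le T+1$. We consider only buffer jobs of this class. Let $Q(t)$ be the remaining work, at the start of slot $t$, of those with $r_j<t$. Then $Q(t)-\Phi_k(t)$ is the total leftover that went unused before slot $t$.

Suppose that this amount is positive, and let $s<t$ be the last slot whose leftover was not used completely. Every job with $r_j<s$ that is unfinished after slot $s$ ran at rate $1$ in $s$. So there are at most $\ell_k(s)\le6\beta$ such jobs, and their remaining work $Q'$ after slot $s$ is at most $12p\beta$. The leftover that went unused in the slots $1,\dots,s$ equals $Q'-(\Phi_k(s)-\ell_k(s))$. By Lemmas~\ref{lem:regular} and~\ref{lem:balance},
\[
Q(t)-\Phi_k(t)\ =\ Q'-\Phi_k(s)+\ell_k(s)\ \le\ 12p\beta+2p\beta+6\beta\ \le\ 20p\beta .
\]
In either case, Lemma~\ref{lem:balance} now gives $Q(t)\le p\,(10\delta N_k(t)+24\beta)$. Hence at most $10\delta N_k(t)+24\beta$ alive jobs have not been started before slot $t$.

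To count the started jobs, let $j$ be the one with the largest index, and consider a slot before $t$ in which $j$ ran. All jobs of smaller index had been released, and each of them that was still unfinished after this slot ran in it at rate $1$. Thus at most $6\beta+1\le7\beta$ jobs are started and unfinished.

Summing over the classes, the number of alive buffer jobs in slot $t$ is at most
\[
10\delta N(t)+31L\beta\ \le\ 10\delta N(t)+\eps m/W .
\]
Since $N(T+1)=0$, fewer than $m$ jobs remain after slot $T$. They can indeed run on separate machines, they finish by time $2T$, and their number only decreases. In a slot $t\le T$, the total rate is at most $\sum_kh_k(t)\le m$. Together with Lemma~\ref{lem:regular}, this shows that we have a plan.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
All steps take polynomial time. In the output, no job completes later than in the plan. So a regular job has flow time at most $d_j-r_j$, and the bound of Lemma~\ref{lem:buffer} remains valid.

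The flow time of a buffer job is $p_j$ plus the number of slots in which it is alive and does not run. The output is eager, so in such a slot all $m$ machines are busy. There are at most $p(J)/m$ slots of this kind. Using Lemma~\ref{lem:rounding} and \eqref{eq:N}, the cost is at most
\[
c(X)+W\Big(10\delta\sum_tN(t)+\frac{\eps m}{W}\cdot\frac{p(J)}{m}\Big)
\ \le\ (1+2\delta+10\delta W+\eps)\,\LP\ \le\ (1+2\eps)\,\LP .
\]
The lemma follows from \eqref{eq:lp}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rounding}}\label{sec:rounding}

For a test vector $a$ let $\mu_a:=\E[a(X)]$. The value $a(X)$ is a sum of independent variables with values in $[0,1]$, one for each job. Let $Z$ be one of them and let $\sigma\in\{-1,1\}$. Since $e^v\le1+v+v^2$ for $|v|\le1$, we have $\E[e^{\sigma\delta Z}]\le\exp((\sigma\delta+\delta^2)\E[Z])$. Therefore
\[
Y_{a,\sigma}:=\exp\big(\sigma\delta\,(a(X)-\mu_a)-\delta^2\mu_a\big)
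\]
has expectation at most $1$. There are at most $10LT$ pairs $(a,\sigma)$, so
\[
\Psi:=\frac{c(X)}{\LP}+\frac{\delta}{10LT}\sum_{a,\sigma}Y_{a,\sigma}
\]
has expectation at most $1+\delta$.

We fix the choices of the jobs one after the other, each time minimizing the conditional expectation of $\Psi$. The first term of $\Psi$ is a sum over the jobs and each $Y_{a,\sigma}$ is a product over the jobs. Hence we can evaluate these conditional expectations in polynomial time up to an additive error of $\delta/(2n)$. We end with an outcome that satisfies $\Psi\le1+2\delta$.

All terms of $\Psi$ are non-negative. Thus $c(X)\le(1+2\delta)\LP$, and $Y_{a,\sigma}\le30LT/\delta$ for all $a$ and $\sigma$. Taking logarithms gives
\[
(1-\delta)\mu_a-\Delta\ \le\ a(X)\ \le\ (1+\delta)\mu_a+\Delta .
\]
By Lemma~\ref{lem:groups}, the discarded options in the support of a test vector have mass at most $2MG$. Therefore
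\[
(1-4\delta)\big(a(y)-2MG\big)\ \le\ \mu_a\ \le\ (1-4\delta)\,a(y).
\]
Combining the last two displays with \eqref{eq:beta} yields \eqref{eq:test}. \qed

\subsection{Proof of Lemma~\ref{lem:balance}}\label{sec:balance}

All jobs and options in this proof belong to class $k$. Let
\[
V:=\sum_{o\text{ open in }t}y_o\cdot|\{t'\in S_o:t'\ge t\}|
\]
be the work that the fractional solution does from slot $t$ on for jobs with $r_j<t$. Let $V'$ be the work that our plan does from slot $t$ on for regular jobs with $r_j<t$. Only jobs whose chosen option is open in $t$ contribute to $V'$.

Each job has total mass $1$, so $V=\sum_{j:\,r_j<t}p_j-\sum_{t'<t}h_k(t')$. By Lemma~\ref{lem:regular}, the same identity holds for $V'$ if we sum only over the regular jobs and replace $h_k$ by $h_k-\ell_k$. Subtracting the two identities gives
\[
\Phi_k(t)=V-V'.
\]
For $t=T+1$ we have $V=V'=0$, so assume that $t\le T$.

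\paragraph{Lower bound.}
By \eqref{eq:test} for the vector (T3), the thick slots contribute at most $2p\Delta$ more to $V'$ than to $V$.

For the thin slots, consider a group with an option that is open in $t$; other groups do not contribute. Let $B_i$ be its last block that contains an option with $r_o<t$. The regular jobs of this group with $r_j<t$ chose options in $B_1,\dots,B_i$. By Lemma~\ref{lem:regular}, their total rate in a thin slot is at most the sum of the pools with index at most $i+1$. All options in $B_1,\dots,B_{i-1}$ are open in $t$, so the part of their pools from slot $t$ on is counted in $V$. The at most two remaining pools hold at most $2\cdot M\cdot2p$ units of work.

By Lemma~\ref{lem:groups} there are at most $G$ such groups. Hence $V'\le V+2p(\Delta+2MG)\le V+2p\beta$.

\paragraph{Upper bound.}
Write $V=A-D$. Here $A:=\sum_{o\text{ open in }t}y_op_o$, and $D$ is the fractional work done for these options before slot $t$. Likewise write $V'=A'-D'$, where $A'$ is the total processing time of the regular jobs whose option is open in $t$, and $D'$ is the work that our plan does for them before slot $t$.

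By \eqref{eq:test} for the vector (T2), and since $A\le2pN_k(t)$,
\[
A-A'\ \le\ 5\delta A+2p\beta\ \le\ 10p\,\delta N_k(t)+2p\beta .
\]
By \eqref{eq:test} for the vector (T4), the thick slots contribute at most $2p\Delta$ more to $D'$ than to $D$. In thin slots, the jobs counted in $D'$ stay within the pools of groups with deadline at least $t$. An option of such a group that uses a slot before $t$ is open in $t$. So the thin slots contribute no more to $D'$ than to $D$. Altogether,
\[
\Phi_k(t)=(A-A')+(D'-D)\ \le\ 10p\,\delta N_k(t)+2p\beta+2p\Delta\ \le\ p\,(10\delta N_k(t)+4\beta).
\]
This completes the proof. \qed

\section{Algorithm for few machines}\label{sec:few}

In this section we prove Lemma~\ref{lem:few}. We need a finer partition of the jobs than before. Two jobs have the same \emph{type} if they agree in $\lfloor\log_{1+\eps}p_j\rfloor$ and in $\lfloor\log_{1+\eps}w_j\rfloor$. There are $O(L^2/\eps^2)$ types.

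\subsection{Definition of a structured near-optimal schedule}

A \emph{state} is an integer vector $q$ with $0\le q_j\le p_j$, which lists the remaining work of all jobs, released or not. Job $j$ is \emph{finished} if $q_j=0$ and \emph{untouched} if $q_j=p_j$. A state is \emph{simple} if for each type there is an index $i$ such that, with at most $10m/\eps$ exceptions, the jobs $j<i$ of this type are finished and the jobs $j\ge i$ of this type are untouched.

The next lemma reorders similar jobs without changing the capacity that they use.

\begin{lemma}\label{lem:exchange}
Consider a slotted schedule and a set $I$ of jobs of one type. We can reschedule $I$, keeping the number of its jobs that run in each slot, such that the following holds at every integer time. In the order of their indices, the jobs of $I$ consist of finished jobs, followed by at most $8m$ arbitrary jobs, followed by untouched jobs.
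\end{lemma}
\begin{proof}
Among all slotted schedules of $I$ with the given number of running jobs in each slot, take one that maximizes $\sum_{j\in I}\sum_t j\cdot t\cdot x_{j,t}$. It has the following property.
\begin{itemize}
\item[($*$)] If $i<j$, and $j$ runs in a slot $t$ in which $i$ does not run, then $j$ runs in every slot $t'>t$ in which $i$ runs.
\end{itemize}
Otherwise we could move a unit of $i$ from $t'$ to $t$ and a unit of $j$ from $t$ to $t'$. This is feasible since $r_i\le r_j<t$, and it increases the sum by $(j-i)(t'-t)>0$.

Fix an integer time $\tau$. Let $i$ be the first job of $I$ that is not finished at time $\tau$, and let $j$ be the last one that is not untouched. If one of them does not exist or if $j\le i$, we are done. Otherwise, pick a slot $t_1\le\tau$ in which $j$ runs and a slot $t_2>\tau$ in which $i$ runs. At most $2m$ jobs run in $t_1$ or $t_2$.

Let $k\in I$ with $i<k<j$ be a job that runs in neither of these slots. By ($*$) for the pair $k,j$, whenever $k$ runs after $t_1$, so does $j$. By ($*$) for the pair $i,k$, whenever $k$ runs before $t_2$, so does $i$, since otherwise $k$ would run in $t_2$. As $t_1<t_2$, job $k$ runs only in slots in which $i$ or $j$ runs. If $p$ is the smallest processing time in $I$, there are at most $4p$ such slots, and they hold at most $4pm$ units of work. So there are at most $4m$ such jobs $k$. In total, at most $6m+2\le8m$ jobs of $I$ have an index in $[i,j]$.
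\end{proof}

We can afford $8m$ additional alive jobs of a type only while many jobs of this type are alive anyway. Therefore we apply the lemma only during such periods.

\begin{lemma}\label{lem:simple}
There is a slotted schedule of cost at most $(1+13\eps)\OPT$ that ends by time $T$ and whose state is simple at every integer time.
\end{lemma}
\begin{proof}
We start with an optimal eager schedule and modify each type separately. Fix a type, and let $n(t)$ be the number of its jobs that are alive in slot $t$ in the optimal schedule. Slot $t$ is \emph{crowded} if $n(t)>m/\eps$.

Consider a maximal sequence $a,\dots,b$ of consecutive crowded slots. A job of the type is \emph{inner} for this sequence if, in the optimal schedule, it is alive only in slots of the sequence. Any other job of the type that is alive during the sequence is also alive in slot $a-1$ or $b+1$. We call it a \emph{boundary job}; there are at most $2m/\eps$ of them. For each sequence we apply Lemma~\ref{lem:exchange} to its inner jobs. They are still processed within the slots $a,\dots,b$, and the schedule remains feasible.

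\emph{States.} The initial state is simple. At the end of a slot $t$ that is not crowded, the jobs of the type have the same remaining work as in the optimal schedule. Those with $r_j\ge t$ are untouched, and all but at most $n(t)\le m/\eps$ of the others are finished.

Now consider the end of a slot in a sequence $a,\dots,b$. The inner jobs satisfy $a-1\le r_j\le b-1$. A job of the type that is neither inner nor a boundary job either has $r_j\le a-2$ and is finished, or has $r_j\ge b$ and is untouched. By Lemma~\ref{lem:exchange}, we need at most $2m/\eps+8m\le10m/\eps$ exceptions.

\emph{Cost.} In slots that are not crowded, the alive jobs of the type are unchanged. Let $t$ be crowded, and suppose that $n'$ inner jobs were alive in $t$ in the optimal schedule. The total remaining work, at the start of slot $t$, of the inner jobs with $r_j<t$ has not changed. It is at most $(1+\eps)p\,n'$, where $p$ is the smallest processing time of the type. Hence at most $(1+\eps)n'$ alive inner jobs are now untouched, and there are at most $8m$ other alive inner jobs. So the number of alive jobs of the type is at most
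\[
(1+\eps)\,n(t)+8m\ \le\ (1+9\eps)\,n(t).
\]
Weights within a type differ by a factor of at most $1+\eps$. Thus the cost grows by a factor of at most $(1+\eps)(1+9\eps)\le1+13\eps$.
\end{proof}

\subsection{Algorithm}

It remains to find the best schedule with simple states, which is a shortest path problem.

\begin{proof}[Proof of Lemma~\ref{lem:few}]
For one type, a simple state is described by an index, at most $10m/\eps$ exceptional jobs, and their remaining work. This gives $2^{O(mL/\eps)}$ possibilities. Hence there are $2^{O(mL^3/\eps^3)}$ simple states, and we can enumerate them within this time.

We build a graph with a vertex $(t,q)$ for each $t\in\{0,\dots,T\}$ and each simple state $q$. There is an arc from $(t-1,q)$ to $(t,q')$ if $q-q'$ is a $0/1$-vector with at most $m$ ones, all of which belong to jobs with $r_j<t$. Its length is the total weight of the jobs with $r_j<t$ and $q_j>0$.

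The paths from $(0,(p_j)_{j\in J})$ to $(T,0)$ are exactly the slotted schedules that end by time $T$ and have only simple states. The length of a path is the cost of its schedule. We output a shortest path, and Lemma~\ref{lem:simple} bounds its length by $(1+13\eps)\OPT$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Afrati} F.~Afrati, E.~Bampis, C.~Chekuri, D.~Karger, C.~Kenyon, S.~Khanna, I.~Milis, M.~Queyranne, M.~Skutella, C.~Stein, and M.~Sviridenko. Approximation schemes for minimizing average weighted completion time with release dates. In \emph{FOCS}, 1999.

\bibitem{ARW23} A.~Armbruster, L.~Rohwedder, and A.~Wiese. A PTAS for minimizing weighted flow time on a single machine. In \emph{STOC}, 2023.

\bibitem{ARW} A.~Armbruster, L.~Rohwedder, and A.~Wiese. A $(2+\varepsilon)$-approximation algorithm for the general scheduling problem in quasipolynomial time. arXiv:2511.16536, 2025.

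\bibitem{AALR} B.~Awerbuch, Y.~Azar, S.~Leonardi, and O.~Regev. Minimizing the flow time without migration. \emph{SIAM J. Comput.}, 31(5), 2002.

\bibitem{Bansal} N.~Bansal. Minimizing flow time on a constant number of machines with preemption. \emph{Oper. Res. Lett.}, 33(3), 2005.

\bibitem{BB} N.~Bansal and J.~Batra. Non-uniform geometric set cover and scheduling on multiple machines. In \emph{SODA}, 2021.

\bibitem{BK} N.~Bansal and J.~Kulkarni. Minimizing flow-time on unrelated machines. In \emph{STOC}, 2015.

\bibitem{Baptiste} P.~Baptiste, P.~Brucker, M.~Chrobak, C.~D\"urr, S.~A. Kravchenko, and F.~Sourd. The complexity of mean flow time scheduling problems with release times. \emph{J. Sched.}, 10(2), 2007.

\bibitem{CK} C.~Chekuri and S.~Khanna. Approximation schemes for preemptive weighted flow time. In \emph{STOC}, 2002.

\bibitem{DLY} J.~Du, J.~Y.-T. Leung, and G.~H. Young. Minimizing mean flow time with release time constraint. \emph{Theor. Comput. Sci.}, 75(3), 1990.

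\bibitem{VL} W.~Fernandez de la Vega and G.~S. Lueker. Bin packing can be solved within $1+\varepsilon$ in linear time. \emph{Combinatorica}, 1(4), 1981.

\bibitem{GK} N.~Garg and A.~Kumar. Minimizing average flow-time: upper and lower bounds. In \emph{FOCS}, 2007.

\bibitem{GKM} N.~Garg, A.~Kumar, and V.~N. Muralidhara. Minimizing total flow-time: the unrelated case. In \emph{ISAAC}, 2008.

\bibitem{HMW} W.~H\"ohn, J.~Mestre, and A.~Wiese. How unsplittable-flow-covering helps scheduling with job-dependent cost functions. In \emph{ICALP}, 2014. arXiv:1403.1376.

\bibitem{Horn} W.~A. Horn. Some simple scheduling algorithms. \emph{Naval Res. Logist. Quart.}, 21(1), 1974.

\bibitem{LR} S.~Leonardi and D.~Raz. Approximating total flow time on parallel machines. \emph{J. Comput. Syst. Sci.}, 73(6), 2007. Preliminary version in \emph{STOC}, 1997.

\bibitem{PSTW} C.~A. Phillips, C.~Stein, E.~Torng, and J.~Wein. Optimal time-critical scheduling via resource augmentation. \emph{Algorithmica}, 32(2), 2002.

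\bibitem{Raghavan} P.~Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. \emph{J. Comput. Syst. Sci.}, 37(2), 1988.

\bibitem{Schrage} L.~Schrage. A proof of the optimality of the shortest remaining processing time discipline. \emph{Oper. Res.}, 16(3), 1968.

\bibitem{SW} P.~Schuurman and G.~J. Woeginger. Polynomial time approximation algorithms for machine scheduling: ten open problems. \emph{J. Sched.}, 2(5), 1999.

\bibitem{SvW} M.~Sviridenko and A.~Wiese. Approximating the configuration-LP for minimizing weighted sum of completion times on unrelated machines. In \emph{IPCO}, 2013.

\end{thebibliography}
\end{document}
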